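\documentclass[a4paper, reqno, 10pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Cob}{\mathrm{Cob}}
\newcommand{\sHilb}{\mathrm{sHilb}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\newcommand{\step}[1]{\par\noindent\textbf{#1.}\ }

\title{The classification of unitary topological field theories in odd dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

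\begin{document}

\begin{abstract}
We classify unitary topological field theories in every odd dimension $n\geq5$, for oriented manifolds, possibly with further stable structure. Starting from Atiyah's axioms alone, we show that each such theory is a finite higher gauge theory coupled to an abelian Chern--Simons theory, and that all of these occur. In the oriented case it follows that there are only countably many theories and that mapping class groups always act through finite groups.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

An $n$-dimensional topological field theory (TFT) in the sense of \cite{Atiyah} assigns a vector space to each closed $(n-1)$-manifold and a linear map to each bordism, compatibly with gluing and disjoint union. The most basic question about these objects is which ones exist. For $n\leq2$ the answer can be read off from the list of manifolds. In higher dimensions the usual response has been to strengthen the axioms. One asks for a fully extended theory, defined on the $(\infty,n)$-category of bordisms of Lurie \cite{Lurie} and Calaque--Scheimbauer \cite{CS}, and the Cobordism Hypothesis \cite{BD, Lurie} trades it for a fully dualizable object. This leaves open what these objects are, and whether a given theory extends at all.

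Much is known when some extension is assumed. Once-extended linear theories in dimension three are those of Reshetikhin and Turaev \cite{RT, BDSV, Lim}. Topological orders, which come by definition with a higher fusion category of operators, were analysed in dimension four in \cite{LKW, JF} and in dimension five in \cite{JFY}. These works suggest that high-dimensional theories are much simpler than three-dimensional ones. They should be gauge theories for finite homotopy types, as in \cite{Quinn, FHLT}, with one further ingredient in odd dimensions, namely an abelian Chern--Simons field of middle degree. Johnson-Freyd and Reutter have described in lectures an approach to the fully extended form of this picture which is modelled on surgery theory. For theories which are not assumed to extend, the literature has concentrated on which manifolds they can tell apart, see \cite{Pairings, KT, Reutter, RSP, GRW, Novey}.

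The goal of this paper is to prove that the expected picture is correct for all unitary theories of odd dimension at least five, with no assumption on extension. A unitary theory is determined by its partition function (Proposition \ref{prop reconstruction}), so the result can be stated as a formula.

\begin{thm*}
Let $n=2q+1\geq5$. An invariant $Z$ of closed oriented $n$-manifolds is the partition function of a unitary TFT if and only if it has the form
$$Z(M)=\sum_{f}\#_M(f)\,z(M,f).$$
Here $f$ runs over the homotopy classes of lifts of the stable normal bundle of $M$ along a fibration $X\to BSO$ whose fibre is a $\pi$-finite $(q-1)$-type, $\#_M(f)$ is the homotopy cardinality of the component of $f$, and $z$ is an abelian Chern--Simons invariant of $X$-manifolds.
\end{thm*}

The last condition means that $z$ is multiplicative, is conjugated by reflection, and takes a boundary $\partial W$ to the Gauss sum of a quadratic function on $H^{q+1}(W,\partial W;A)$, where $A$ is a local system of finite abelian groups on $X$. The precise statement, which also covers spin and other stable structures, is Theorem \ref{thm main}. As consequences, there are only countably many oriented unitary theories in these dimensions, their partition functions take cyclotomic values, and all their mapping class group representations have finite image. The last statement is false in dimension three \cite{Funar}.

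The proof extracts $X$ and $A$ from the theory. Operators supported on a complex of dimension less than $q$ commute with each other, by general position. We show that their joint spectra form a representable functor, and $X$ is the representing space. Once a map to $X$ is fixed, the theory is insensitive to all surgeries but the middle one, and the effect of the middle surgery is governed by a finite abelian group.

Several ideas are borrowed. Recovering a target from the idempotents of reflection positive gluing algebras is the method of Freedman, Lov\'asz and Schrijver for graph parameters \cite{FLS}. The representing space is built as in Brown's theorem \cite{Brown62}. Removing the operators of low dimension first is the strategy of \cite{LKW, JF, JFY}, and the calculus of coloured spheres imitates \cite{RT}. The quadratic functions are of the kind studied in \cite{Brown72, HS}. We make no claim about non-unitary theories.

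\step{Organization of the paper}
Part 1 sets up the objects to be classified. Section \ref{sec unitary} recalls unitary theories, and Section \ref{sec examples} constructs the theories which appear in the theorem.

Part 2 shows that there are no others. We study operators supported on complexes in Section \ref{sec operators}, construct $X$ in Section \ref{sec X}, and construct $z$ in Section \ref{sec ungauged}. The group $A$ appears in Section \ref{sec Wilson} and the quadratic function in Section \ref{sec Q}. Section \ref{sec main} contains the classification and its consequences.

\step{Conventions}
\begin{enumerate}
\item Throughout, $n=2q+1$ with $q\geq2$. Manifolds are smooth and compact, and $I=[0,1]$.
\item A \emph{structure} is a space $B$ with a map to $BSO$, having countably many components and countable homotopy groups. A \emph{$B$-manifold} is a manifold with a lift of its stable normal bundle to $B$. A \emph{$B$-embedding} is an embedding of codimension zero together with a homotopy between the two structures on its source.
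\item We write $\Map_B(K,X)$ for the derived space of maps over $B$ and $[K,X]_B$ for its set of components. A map is \emph{$k$-connected} if it is bijective on $\pi_i$ for $i<k$ and surjective on $\pi_k$. A space is \emph{$\pi$-finite} if it has finitely many components, each with finite homotopy groups of which almost all vanish.
\item A surgery has \emph{index} $j$ if its trace consists of a $j$-handle. Surgeries on $B$-manifolds always come with a $B$-structure on the trace.
\end{enumerate}

\part{Unitary theories and their examples}

In this part we explain why a unitary theory is the same thing as a reflection positive invariant of closed manifolds. We then use this description to construct examples.

\section{Unitary topological field theories}\label{sec unitary}

\subsection{Reflection positivity}

Let $n\Cob^B$ be the symmetric monoidal category of closed $(n-1)$-dimensional $B$-manifolds and isomorphism classes of $B$-bordisms. All its objects are dualizable. As in \cite{CS}, we picture a bordism as embedded in $I\times\R^\infty$. Reflecting the first coordinate carries the normal bundle along, and turns $M\colon Y_0\to Y_1$ into a $B$-bordism $\ol M\colon Y_1\to Y_0$. This involution is compatible with composition and disjoint union. For $M\colon\emptyset\to Y$, the double $\ol M\circ M$ is the boundary of the $B$-manifold $M\times I$.

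Let $\sHilb$ denote the category of finite-dimensional $\mathbb Z/2$-graded Hilbert spaces and even maps, with the Koszul symmetry.

\begin{defn}
A \emph{unitary TFT} is a symmetric monoidal functor $Z\colon n\Cob^B\to\sHilb$, with unitary coherence isomorphisms, such that $Z(\ol M)=Z(M)^*$.

A \emph{positive invariant} is a complex-valued function $Z$ on isomorphism classes of closed $n$-dimensional $B$-manifolds such that $Z(\emptyset)=1$, $Z(M\amalg M')=Z(M)Z(M')$, and for all $M_1,\dots,M_r\colon\emptyset\to Y$ the matrix $\big(Z(\ol{M_i}\circ M_j)\big)_{i,j}$ is Hermitian and positive semidefinite.
\end{defn}

\begin{rem}\label{rem even}
For $B=BSO$ the grading plays no role. In this case the reflection of the coevaluation of $Y$ is the evaluation composed with the symmetry. Let $v$ be a member of a homogeneous orthonormal basis of $Z(Y)$ and let $v'$ be the dual basis vector. Applying this identity to $v\otimes v'$ gives $\|v'\|^2=(-1)^{|v|}$, so $Z(Y)$ is even.
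\end{rem}

The next proposition combines the universal construction of \cite{BHMV} with a theorem of Doplicher and Roberts, and we do not claim it as new. Their theorem \cite{DR}, see also \cite{Mueger}, concerns a symmetric monoidal $C^*$-category with duals, direct sums, subobjects and $\End(1)=\C$. It states that such a category has a symmetric monoidal $*$-functor to $\sHilb$, which is unique up to unitary monoidal isomorphism.

\begin{prop}\label{prop reconstruction}
Taking partition functions is a bijection from isomorphism classes of unitary TFTs to positive invariants. A linear relation between bordisms holds in a unitary TFT as soon as it holds for every way of closing them up.
\end{prop}

\begin{proof}
The partition function of a unitary TFT is clearly positive. Conversely, let $Z$ be a positive invariant. Linearize $n\Cob^B$ and adjoin direct sums. For $f\colon Y_0\to Y_1$ let $\hat f=(f\otimes \mathrm{id})\circ\mathrm{coev}$, and let $\|\hat f\|^2\geq0$ be the value of $Z$ on the double of $\hat f$. By the Cauchy--Schwarz inequality, $\|\hat f\|=0$ if and only if $Z$ vanishes on all closures of $f$. Such morphisms form a monoidal ideal which is stable under reflection. Let $\mathcal C$ be the quotient. It has $\End(\emptyset)=\C$, and the spaces $\Hom(\emptyset,Y)$ are pre-Hilbert spaces.

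For $v\colon\emptyset\to Y$, the morphism $v\otimes\mathrm{id}$ acts on these spaces as $\|v\|$ times an isometry, so it and its adjoint are bounded by $\|v\|$. From $f=(\mathrm{id}\otimes\mathrm{ev})\circ(\hat f\otimes\mathrm{id})$ we see that the operators $f\otimes\mathrm{id}$ are bounded by $\|\mathrm{ev}\|\,\|\hat f\|$. If $\|f\|$ is the supremum of their norms, then also $\|\hat f\|\leq\|\mathrm{coev}\|\,\|f\|$. The completion of $\End(Y)$ is therefore a $C^*$-algebra which is reflexive as a Banach space, and hence is finite-dimensional. After splitting projections, the theorem of Doplicher and Roberts applies to $\mathcal C$ and gives a unitary TFT with partition function $Z$.

Any unitary TFT with partition function $Z$ kills the morphisms with $\|\hat f\|=0$. So it factors through $\mathcal C$, which gives uniqueness and the last assertion.
\end{proof}

From now on we use the same letter for a theory and for its partition function.

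\subsection{Insertions}

Let $N$ be $B$-embedded in the interior of a bordism $M\colon Y_0\to Y_1$, and let $r\in Z(\partial N)$. Removing the interior of $N$ and feeding $r$ into the new boundary gives a linear map $Z(M;r)\colon Z(Y_0)\to Z(Y_1)$ of the same parity as $r$. We call it the \emph{insertion} of $r$. It depends only on the isotopy class of the embedding, and inserting the vector $Z(N)$ gives back $Z(M)$.

\begin{lemma}\label{lem star}
Let $N'\subset Y$ have codimension zero. The insertions at $N'\times[\frac13,\frac23]\subset Y\times I$ form an algebra of operators on $Z(Y)$ which is closed under adjoints. If it is graded commutative, then it is even and is spanned by mutually orthogonal self-adjoint projections.
\end{lemma}

\begin{proof}
Two stacked copies of the hole fit inside one copy, so these operators form an algebra. The hole is symmetric under reflection. The adjoint of an insertion is therefore given by the same manifold, with a covector applied to the boundary of the hole. By duality this is again the insertion of a vector. In the graded commutative case an odd operator $T$ satisfies $TT^*+T^*T=0$ and so vanishes. What remains is a finite-dimensional commutative $C^*$-algebra.
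\end{proof}

\section{Finite path integrals and abelian Chern--Simons theories}\label{sec examples}

\subsection{Finite path integrals}

For a $\pi$-finite space $S$ and a function $\phi$ on $\pi_0S$, set
$$\#(S,s)=\prod_{i\geq1}|\pi_i(S,s)|^{(-1)^i},\qquad \int_S\phi=\sum_{s\in\pi_0S}\#(S,s)\,\phi(s).$$
For a map $S\to T$ of $\pi$-finite spaces with homotopy fibres $S_t$ one has the Fubini formula $\int_S\phi=\int_{t\in T}\int_{S_t}\phi$, see \cite[Section 2.1]{RSP}. If $X\to B$ has $\pi$-finite fibres and $L$ is a finite complex over $B$, then $\Map_B(L,X)$ is $\pi$-finite. We abbreviate $\#_L(f)=\#(\Map_B(L,X),f)$.

\begin{lemma}\label{lem gauging}
Let $X\to B$ have $\pi$-finite fibres and let $z$ be a positive invariant of $X$-manifolds. Then $Z(M)=\int_{f\in\Map_B(M,X)}z(M,f)$ is a positive invariant of $B$-manifolds.
\end{lemma}

\begin{proof}
Multiplicativity is clear. Given $M_i\colon\emptyset\to Y$, the Fubini formula gives
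$$Z(\ol{M_i}\circ M_j)=\int_{g\in\Map_B(Y,X)}\int_{f_i}\int_{f_j}z\big(\ol{(M_i,f_i)}\circ(M_j,f_j)\big),$$
where $f_i$ runs over the space of extensions of $g$ to $M_i$. For each $g$ the inner integrals form a positive semidefinite matrix.
\end{proof}

\subsection{Quadratic actions}

\begin{defn}\label{def action}
A \emph{quadratic action} on a structure $X$ consists of
\begin{enumerate}
\item a local system $A$ of finite abelian groups on $X$, with a perfect $(-1)^{q+1}$-symmetric pairing $b\colon A\otimes A\to U(1)$, and
\item a homomorphism $Q$ to $U(1)$ from the bordism group of pairs $(W,x)$, where $W$ is a closed $X$-manifold of dimension $n+1$ and $x\in H^{q+1}(W;A)$,
\end{enumerate}
such that $Q(W,x+y)=Q(W,x)\,Q(W,y)\,\langle b(x\cup y),[W]\rangle$.
\end{defn}

If $W$ has boundary and $x\in H^{q+1}(W,\partial W;A)$, we define $Q_W(x)$ by extending $x$ by zero to the double of $W$. Since $Q$ is trivial on zero classes, this agrees with $Q(W,x)$ for closed $W$. It is invariant under bordisms of manifolds with boundary over which the relative class extends. In particular it is unchanged when $x$ is extended by zero along an $X$-embedding.

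Let $\Gamma(W)$ be the space of sections over $W$, vanishing on $\partial W$, of the bundle with fibre $K(A,q+1)$. Its homotopy groups are $\pi_i\Gamma(W)=H^{q+1-i}(W,\partial W;A)=H_{q+1+i}(W;A)$.

\begin{defn}
The \emph{Gauss sum} of a connected $X$-manifold $W$ of dimension $n+1$ is
\begin{equation}\label{eq Gauss}
G(W)=|A|^{(-1)^q\chi(W)/2}\int_{\Gamma(W)}Q_W .
\end{equation}
We extend it multiplicatively to disconnected $W$. An \emph{abelian Chern--Simons invariant} for $(A,b,Q)$ is a multiplicative invariant $z$ of closed $n$-dimensional $X$-manifolds such that $z(\emptyset)=1$, $z(\ol M)=\ol{z(M)}$, and $z(\partial W)=G(W)$ for every $W$.
\end{defn}

On $M\times I$ the cup pairing vanishes, so $Q_{M\times I}$ is a character. Hence
\begin{equation}\label{eq modulus}
|z(M)|^2=G(M\times I)\in\Big\{0,\ \prod_{i\geq0}|H^{q-i}(M;A)|^{(-1)^i}\Big\}.
\end{equation}

\begin{prop}\label{prop anomaly}
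A quadratic action has an abelian Chern--Simons invariant if and only if $G(W)=1$ for all closed $W$. The invariant is then unique up to multiplication by a character of the bordism group $\Omega_n^X$.
\end{prop}

\begin{proof}
The condition is necessary because $z(\emptyset)=1$. Assume that it holds.

\step{The Gauss sum depends only on the boundary}
Consider a surgery in the interior of $W$ which replaces $P=S^j\times D^{n+1-j}$ by $P'=D^{j+1}\times S^{n-j}$, and write $W=W_0\cup P$. Apply the Fubini formula to the restriction of sections to $P$. The fibre over the zero section is $\Gamma(W_0)$. Nonzero classes $y\in H^{q+1}(P;A)$ exist only if $j=q+1$, and we claim that they contribute nothing. Let $u$ be the core sphere of $P$ with a coefficient in $A$. Then $Q_W(u)=1$, since $P$ embeds in a sphere. Translation by $u$ preserves the set of classes restricting to $y$, and multiplies $Q_W$ on it by $b(y,u)^{\pm1}$. This factor is nontrivial for some $u$, which proves the claim.

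Thus $G(W_0\cup P)=\lambda\,G(W_0)$ with $\lambda>0$ independent of $W_0$. Similarly $G(W_0\cup P')=\lambda'G(W_0)$. Taking $W_0=\ol P$ shows that $\lambda=\lambda'$, so $G$ is invariant under interior surgeries. If $\partial W=\partial W'$, then $W$ is bordant relative to its boundary to $W'\amalg(W\cup\ol{W'})$. Therefore $G(W)=G(W')$.

\step{Extension to all manifolds}
It follows that $|G(W)|^2=G(\partial W\times I)$. The closed $X$-manifolds $M$ with $G(M\times I)>0$ form a cancellative commutative monoid, and $\partial W\mapsto G(W)/|G(W)|$ is a character of the submonoid of boundaries. As $U(1)$ is divisible, it extends to a character $\psi$ of the whole monoid. Put $z(M)=\psi(M)G(M\times I)^{1/2}$ on this monoid, and $z(M)=0$ otherwise. We have $z(\ol M)=\ol{z(M)}$ because $\psi(M\amalg\ol M)=1$.

The quotient of two solutions is a character of the same monoid which is trivial on boundaries. So it is defined on a subgroup of $\Omega_n^X$, and extends to all of $\Omega_n^X$.
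\end{proof}

\begin{ex}
For $A=0$ the invariants $z$ are the characters of $\Omega_n^X$. Lemma \ref{lem gauging} then yields finite gauge theories as in \cite{Quinn, RSP}.
\end{ex}

\begin{ex}
Let $q$ be odd, $X=BSO$, $A=\mathbb Z/5$, and $Q(W,x)=\exp(2\pi i\langle x^2,[W]\rangle/5)$. For closed $W$ the intersection form modulo $5$ is Witt equivalent to a multiple of $\langle1\rangle$, whose normalized Gauss sum is $1$. We obtain an invariant with $z(S^n)=1/\sqrt5$.
\end{ex}

\begin{prop}\label{prop CS positive}
Every abelian Chern--Simons invariant is positive.
\end{prop}

\begin{proof}
The bordism classes which contain a manifold with $z\neq0$ form a subgroup $\Omega'\subset\Omega_n^X$. Let $M_1,\dots,M_r\colon\emptyset\to Y$. Since $[\ol{M_i}\circ M_j]=[\ol{M_1}\circ M_j]-[\ol{M_1}\circ M_i]$, the matrix $z(\ol{M_i}\circ M_j)$ splits into blocks indexed by cosets of $\Omega'$. We may assume that there is one block. Adding to $M_j$ a closed manifold with $z\neq0$ does not affect positivity. So we may also assume that there are bordisms $W_j$ from $M_1$ to $M_j$ relative to $Y$.

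Now $z(\ol{M_i}\circ M_j)=G(\ol{W_i}\cup_{M_1}W_j)$. The Euler characteristic factor in \eqref{eq Gauss} only rescales rows and columns by the same positive numbers. By the Fubini formula, the remaining factor is
$$\int_y\int_{x_i}\int_{x_j}Q(\ol{x_i}\cup x_j).$$
Here $y$ runs over the sections on $M_1$ which vanish on $Y$, and $x_j$ runs over the extensions of $y$ to $W_j$ which vanish on the rest of the boundary. For fixed $y$, bordism invariance gives $Q(\ol x\cup x')Q(\ol{x'}\cup x'')=Q(\ol x\cup x'')$. Hence $Q(\ol x\cup x')=\ol{\psi(x)}\psi(x')$ for some function $\psi$, and the matrix is positive semidefinite.
\end{proof}

\part{The structure of a unitary theory}

We now fix a structure $B$ and a unitary TFT $Z$ for $B$-manifolds, and extract from it the data of Section \ref{sec examples}. In this part a \emph{complex} is a finite CW complex over $B$, maps and homotopies are over $B$, and $L^j$ is the $j$-skeleton of $L$.

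\section{The algebra of operators supported on a complex}\label{sec operators}

\subsection{Thickenings}

We recall the standard facts about thickenings in the stable range. They follow from general position and immersion theory, see \cite{Wall}. Let $L$ be a complex of dimension at most $q$.
\begin{enumerate}
\item There is an $n$-dimensional $B$-handlebody $N(L)$, with one $j$-handle for each $j$-cell, and an equivalence $L\simeq N(L)$. The $B$-manifold $N(L)\times I$ depends only on the simple homotopy type of $L$. Attaching a cell of dimension at most $q$ to $L$ amounts to attaching a handle to $N(L)\times I$.
\item Every map from $L$ to an $n$-dimensional $B$-manifold is homotopic to a $B$-embedding of $N(L)$ into the interior. If $\dim L\leq q-1$, then homotopic $B$-embeddings are isotopic.
\item The map $\partial N(L)\to L$ is $q$-connected. The double $DL=\partial(N(L)\times I)$ maps to $L$ by a $(q+1)$-connected map.
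\end{enumerate}

\subsection{The functors $R$ and $F$}

\begin{defn}
For a complex $K$ of dimension at most $q-1$, let $R(K)=Z(\partial N(K))$.
\end{defn}

By (2), an element of $R(K)$ can be inserted along any map from $K$ to a bordism, and the result depends only on the homotopy class of the map. Taking the bordism to be $N(K')$ makes $R$ a functor on the homotopy category of such complexes. It takes disjoint unions to tensor products. The fold map $K\amalg K\to K$ therefore makes $R(K)$ a graded commutative algebra, naturally in $K$, with unit $Z(N(K))$. Two insertions along homotopic maps amount to the insertion of the product.

\begin{lemma}\label{lem R}
The algebra $R(K)$ is a product of copies of $\C$. For any map from $K$ to a closed $(n-1)$-manifold $Y$, its idempotents act on $Z(Y)$ by self-adjoint projections.
\end{lemma}

\begin{proof}
By general position we can choose the thickening of $K$ in $Y\times I$ as in Lemma \ref{lem star}, which then applies to the image of $R(K)$. By (3) we can push $K$ into $Y=\partial N(K)$. In this case the action is the regular representation, which is faithful.
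\end{proof}

Let $F(K)$ be the finite set of characters of $R(K)$, and let $e_g$ be the primitive idempotent belonging to $g\in F(K)$. Then $F$ is contravariant and $F(K\amalg K')=F(K)\times F(K')$. We extend it by one dimension.

\begin{defn}
For a complex $L$ of dimension at most $q$ and $g\in F(L^{q-1})$, set
$$\mu_L(g)=Z(DL;e_g),\qquad F(L)=\{g\in F(L^{q-1}):\mu_L(g)\neq0\}.$$
\end{defn}

We can move $L^{q-1}$ into $\partial N(L)$, where $e_g$ acts by a self-adjoint projection. Hence $\mu_L(g)=\|Z(N(L);e_g)\|^2$. In particular $\mu_L$ is positive on $F(L)$, and the two definitions of $F(L)$ agree when $\dim L\leq q-1$.

\begin{lemma}\label{lem F}
This defines a contravariant functor $F$ on the homotopy category of complexes of dimension at most $q$. Simple homotopy equivalences preserve $\mu$.
\end{lemma}

\begin{proof}
Let $\varphi\colon L\to L'$ be cellular, $g'\in F(L')$ and $g\in F(L^{q-1})$. In $N(L')$ insert $e_{g'}$ along $L'^{q-1}$ and $e_g$ along $\varphi|L^{q-1}$. The resulting vector is nonzero exactly when $g=\varphi^*g'$. This shows that $\varphi^*g'$ depends only on the homotopy class of $\varphi$. By (2) we can arrange that the second insertion takes place inside a copy of $N(L)$ which is disjoint from the first. So $Z(N(L);e_{\varphi^*g'})\neq0$, that is, $\varphi^*g'\in F(L)$.

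If $\varphi$ is a simple homotopy equivalence, then $DL\cong DL'$, and $\mu_L(g)$ is the sum of the $\mu_{L'}(g')$ with $\varphi^*g'=g$. For $g\in F(L)$ this sum has exactly one nonzero term.
\end{proof}

\subsection{Attaching a cell}

Let $\dim K\leq q-1$ and $L=K\cup e$, where $e$ is a cell of dimension $j\leq q$. The cell determines a surgery of index $j$ in the interior of $N(K)$, whose trace is equivalent to $L$. Call the result $N_e$. It has the same boundary as $N(K)$. The map $N_e\to L$ is $(n-j)$-connected, so $L^{q-1}$ lifts to $N_e$ uniquely up to homotopy.

\begin{prop}\label{prop cell}
Let $h\in F(L)$ restrict to $g\in F(K)$. Then in $R(K)$ we have
\begin{equation}\label{eq local}
Z(N_e;e_h)=\frac{\mu_L(h)}{\mu_K(g)}\,e_g .
\end{equation}
Let moreover $K\to K'$ be a cellular map with $\dim K'\leq q$, let $L'=K'\cup e$ be the pushout, and let $g'\in F(K')$ restrict to $g$. Then
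\begin{equation}\label{eq MV}
\sum_{h'}\mu_{L'}(h')=\frac{\mu_{K'}(g')\,\mu_L(h)}{\mu_K(g)},
\end{equation}
where the sum runs over the $h'\in F(L')$ which restrict to $g'$ and to $h$. In particular, such an $h'$ exists.
\end{prop}

\begin{proof}
Multiplication by $e_g$ on $R(K)$ is the insertion along a copy of $K$ in a collar of $\partial N(K)$. Inside $N_e$, this copy is homotopic to the restriction of $L^{q-1}\to N_e$, because both maps lift the inclusion $K\subset L$. So the vector $Z(N_e;e_h)$ is fixed by $e_g$, and is therefore a multiple of $e_g$. Its inner product with $Z(N(K))$ is $\mu_L(h)$, since $\ol{N(K)}\circ N_e=DL$. The inner product of $e_g$ with $Z(N(K))$ is $\mu_K(g)$. This proves \eqref{eq local}.

Now embed $N(K)$ and $N(K'^{q-1})$ disjointly in $DK'$. Replacing $N(K)$ by $N_e$ turns $DK'$ into $DL'$. Insert $e_{g'}$ along $K'^{q-1}$ and $e_h$ along $L^{q-1}$. The product of their images in $R(L'^{q-1})$ is the sum of the idempotents restricting to $g'$ and $h$, so the result is the left side of \eqref{eq MV}. By \eqref{eq local} it is also the right side.
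\end{proof}

\section{The space of gauge fields}\label{sec X}

\subsection{Representability}

The last sentence of Proposition \ref{prop cell} is a Mayer--Vietoris property, and it allows us to run Brown's argument.

\begin{prop}\label{prop X}
There is a space $X$ over $B$, whose homotopy fibres are $(q-1)$-types, with a natural bijection $[L,X]_B\cong F(L)$ for complexes $L$ of dimension at most $q$.
\end{prop}

\begin{proof}
We construct complexes $\emptyset=X_0\subset X_1\subset\cdots$ of dimension at most $q$, with compatible elements $u_i\in F(X_i)$. An \emph{extension problem} consists of a pair $K\subset L=K\cup e$ as in Proposition \ref{prop cell}, a cellular map $\varphi\colon K\to X_i$, and an element $h\in F(L)$ with $h|K=\varphi^*u_i$. It can be solved at any later stage $k$: put $X_{k+1}=X_k\cup e$, and use Proposition \ref{prop cell} to choose $u_{k+1}$ restricting to $u_k$ and to $h$. Up to homotopy there are countably many problems for each $i$. So we can arrange that each of them is eventually solved. Let $X_\infty$ be the union.

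Pulling back the $u_i$ defines a natural map $[L,X_\infty]_B\to F(L)$. Let $K\subset L$ be any pair of complexes of dimension at most $q$, and let $h\in F(L)$. We claim that every map $K\to X_\infty$ inducing $h|K$ extends to a map inducing $h$. By induction we may assume that $L=K\cup e$. Since $h$ is determined by its restriction to $K^{q-1}\cup e$, we may replace $K$ by $K^{q-1}$, and then we have one of the problems solved above. Taking $K=\emptyset$ shows that our natural map is surjective. Applying the claim to $L\amalg L\subset L\times I$ shows that it is injective when $\dim L\leq q-1$.

Factor $X_\infty\to B$ as a $q$-connected map $X_\infty\to X$ followed by a map whose homotopy fibres are $(q-1)$-types. Then $[L,X_\infty]_B\to[L,X]_B$ is bijective for $\dim L\leq q-1$ and surjective for $\dim L=q$. In the second case $[L,X]_B$ injects into $[L^{q-1},X]_B=F(L^{q-1})$, and by the above its image is $F(L)$.
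\end{proof}

From now on we identify $F(L)$ with $[L,X]_B$.

\subsection{Finiteness}

\begin{prop}\label{prop finite}
The homotopy fibres of $X\to B$ are $\pi$-finite.
\end{prop}

\begin{proof}
Let $\Phi$ be a homotopy fibre, and consider complexes which map constantly to the corresponding point of $B$. The sets of free homotopy classes $[K,\Phi]=F(K)$ are finite for $\dim K\leq q-1$. So $\Phi$ has finitely many components, and $\pi=\pi_1(\Phi,x)$ has finitely many orbits on each $\pi_j(\Phi,x)$. It remains to show that $\pi$ is finite.

Let $K'$ be a wedge of circles and let $g'\colon K'\to\Phi$ be a based map with image $\pi'\subset\pi$ on fundamental groups. Apply \eqref{eq MV} to $K=\mathrm{pt}$ and $L=S^1$. Summing over $h$, we see that the classes in $F(K'\vee S^1)$ which extend $g'$ have total weight $C\mu_{K'}(g')$. Taking $h$ trivial, we see that the extension which is trivial on the new circle has weight $p\,\mu_{K'}(g')$. Here $C$ and $p$ are positive and do not depend on $(K',g')$.

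For $\gamma\in\pi'$, consider the extension which sends the new circle to $\gamma$. Sliding the new circle over $K'$ carries it to the trivial extension, so it also has weight $p\,\mu_{K'}(g')$. These extensions are pairwise distinct, since an element of $\pi$ which centralizes $\pi'$ fixes $\gamma$. Hence $|\pi'|\leq C/p$. This bound holds for every finitely generated subgroup $\pi'$, so $\pi$ is finite.
\end{proof}

\subsection{The weights}

\begin{prop}\label{prop weights}
There is a function $c\colon\pi_0X\to\R_{>0}$ such that
$$\mu_L(f)=c^{\chi(L)}\,\#_L(f)$$
for every connected complex $L$ of dimension at most $q$ and every $f\in[L,X]_B$. Here $c$ is evaluated on the component containing $f(L)$.
\end{prop}

\begin{proof}
Put $\rho(L,f)=\mu_L(f)/\#_L(f)$. This is multiplicative under disjoint union and invariant under simple homotopy equivalence. We show that attaching a $j$-cell multiplies $\rho$ by a number $c_j$ which depends only on the component of $X$, and that $c_jc_{j+1}=1$. The proposition follows with $c=c_0$. By the Fubini formula, \eqref{eq MV} also holds with $\#$ in place of $\mu$.

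For $j=q$ apply both versions of \eqref{eq MV} to $K=S^{q-1}$, $L=D^q$ and the attaching map $K\to K'$. The sums have a single term. So $\rho(L')/\rho(K')=\rho(D^q)/\rho(S^{q-1})$, which depends only on the component.

Let $1\leq j<q$ and assume the claim for cells of higher dimension. Let $L=K\cup e$ with $\dim e=j$, and let $h\colon L\to X$ have restriction $g$. The $q$-cells contribute the same factors to $\rho(L,h)$ and $\rho(K,g)$, so we may assume that $\dim K\leq q-1$. There are finitely many extensions of $g$ over $e$ up to homotopy relative to $K$. Form $K'$ by attaching to $K$ one copy of $e$ for each of them, and let $g'\colon K'\to X$ be the resulting map.

Any extension $h'$ of $g'$ to $L'=K'\cup e$ agrees on $e$, up to homotopy, with $g'$ on one of the copies. It therefore extends over a $(j+1)$-cell joining $e$ to that copy, and the resulting complex collapses onto $K'$. Hence $\rho(L',h')=c_{j+1}^{-1}\rho(K',g')$ for all such $h'$. Dividing the two versions of \eqref{eq MV} now gives $\rho(L,h)=c_{j+1}^{-1}\rho(K,g)$.

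Finally, for $j=0$ the claim is multiplicativity, and $c_0c_1=1$ because an interval collapses to a point.
\end{proof}

\section{The theory in a fixed gauge field}\label{sec ungauged}

A \emph{skeleton} of a $B$-manifold $M$ is a $(q-1)$-connected map $K\to M$ from a complex of dimension at most $q-1$. For a skeleton, $\Map_B(M,X)\to\Map_B(K,X)$ is an equivalence onto a union of components. In particular $\#_M(f)=\#_K(f|K)$.

\begin{defn}
For a closed $n$-dimensional $X$-manifold $(M,f)$, choose a skeleton $K$ and set
$$z(M,f)=\frac{Z(M;e_{f|K})}{\#_M(f)}.$$
\end{defn}

This does not depend on the choice. Indeed, a second skeleton $K'$ factors through $K$ up to homotopy, so inserting $e_{f|K'}$ in addition does not change the numerator. The same is true with $K$ and $K'$ exchanged.

For $0\leq j\leq q$ we keep the notation $c_j=c^{(-1)^j}$.

\begin{prop}\label{prop z}
The invariant $z$ has the following properties.
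\begin{enumerate}
\item $Z(M)=\int_{f\in\Map_B(M,X)}z(M,f)$.
\item A surgery of index $j\leq q$ on an $X$-manifold multiplies $z$ by $c_j$.
\item It is a positive invariant of $X$-manifolds.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Choose a finite CW structure on $M$ and insert $1=\sum e_g\in R(M^{q-1})$. Since $N(M^q)$ embeds in $M$, only the elements $g\in F(M^q)$ contribute. We have $F(M^q)=[M^q,X]_B=[M,X]_B$.

(2) Let the surgery turn $(M,f)$ into $(M',f')$. Choose a skeleton $K$ of $M$. After an isotopy the surgery takes place inside $N(K)$, and replaces it by $N_e$ for a $j$-cell $e$. Let $L=K\cup e$, and let $h\colon L\to X$ be given by the structure on the trace. Then $L^{q-1}\to N_e\subset M'$ is a skeleton of $M'$, and $\#_{M'}(f')=\#_L(h)$. By \eqref{eq local} and Proposition \ref{prop weights},
$$Z(M';e_h)=c_j\,\frac{\#_L(h)}{\#_K(f|K)}\,Z(M;e_{f|K}).$$

(3) Multiplicativity is clear. Let $M_1,\dots,M_r\colon\emptyset\to Y$ be $X$-bordisms, and let $P$ be their union along $Y$. This is a finite complex over $X$, and all our manifolds are $P$-manifolds. We use surgery below the middle dimension \cite{Kreck}: a $P$-manifold of dimension $2q$ or $2q+1$ can be changed by finitely many interior surgeries of index at most $q$ so that its map to $P$ is $q$-connected.

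Apply this first to $Y$, with trace $T\colon Y\to Y'$. The bordism $\ol T\circ T$ is obtained from $Y\times I$ by one surgery of index $j$ for each $j$-handle of $T$. By (2), replacing each $M_i$ by $T\circ M_i$ multiplies the matrix $z(\ol{M_i}\circ M_j)$ by a positive constant. Next apply it to each $M_i$. This multiplies the $i$th row and the $i$th column by the same positive constant.

So we may assume that $Y$ and all $M_i$ map to $P$ by $q$-connected maps. Then $Y\to M_i$ is $(q-1)$-connected, and a skeleton $K$ of $Y$ is a skeleton of every $\ol{M_i}\circ M_j$. If $g$ is the given map $K\to X$, then
$$z(\ol{M_i}\circ M_j)=\#_K(g)^{-1}\,\big\langle Z(M_i),\,e_g\cdot Z(M_j)\big\rangle .$$
This matrix is positive semidefinite by Lemma \ref{lem R}.
\end{proof}

By Proposition \ref{prop reconstruction}, $z$ is the partition function of a unitary TFT for $X$-manifolds, and (2) holds for surgeries in the interior of any bordism. A surgery of index $j\geq q+2$ undoes one of index $n+1-j\leq q$. It therefore multiplies $z$ by
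\begin{equation}\label{eq high}
c_j:=c^{-(-1)^j}\qquad(j\geq q+2).
\end{equation}
Only surgeries of index $q+1$ remain to be understood. Since $z$ is multiplicative, we can treat the components of $X$ separately. In the next two sections we assume that $X$ is connected.

\section{Operators in the middle dimension}\label{sec Wilson}

\subsection{Parametrized spheres}

Fix an $X$-structure on $\DD=D^{q+1}\times D^{q+1}$. The two halves of its boundary give $X$-bordisms
$$U=S^q\times D^{q+1},\qquad V=D^{q+1}\times S^q$$
from $\emptyset$ to $\Sigma=S^q\times S^q$. A \emph{parametrized sphere} in an $X$-manifold is an $X$-embedding of $U$. A surgery of index $q+1$ replaces a parametrized sphere by $V$. Elements of $H=z(\Sigma)$ can be inserted along parametrized spheres.

In the $n$-sphere $S=\ol V\circ U$, the core of $U$ bounds a standard disc, which induces its framing. Any other embedding $D^{q+1}\to S$ is obtained from this one by an ambient isotopy, so its boundary is the core of a parametrized sphere. The space of such embeddings is equivalent to $SO(n+1)/SO(q)$, which is simply connected. Hence the parametrization is well defined up to isotopy. The following constructions are defined by discs in $S$, and are transported to other manifolds by $X$-embeddings.
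\begin{itemize}
\item A \emph{trivial sphere} is the boundary of a disc in a ball which meets no other insertion.
\item \emph{Parallel copies} of a sphere are the boundaries of parallel discs. Its \emph{reverse} is the boundary of the same disc with reflected parametrization.
\item A \emph{meridian} is the boundary of a small disc which meets the core of $U$ once, positively.
\item Joining two disjoint discs by a band gives a single disc. Its boundary is the \emph{band sum} of the two spheres. It lies in a neighbourhood $U\natural U$ of the two spheres and the band.
\end{itemize}

\subsection{The group of colours}

\begin{prop}\label{prop colours}
There are a finite abelian group $A$, a perfect $(-1)^{q+1}$-symmetric pairing $b$ on $A$, and a basis $(w_a)_{a\in A}$ of $H$ with the following properties. We say that a sphere has \emph{colour} $a$ if $w_a$ is inserted along it.
\begin{enumerate}
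\item A sphere of colour $0$ can be erased, and so can a trivial sphere of any colour.
\item Two spheres of colour $a$ can be replaced by a band sum of colour $a$.
\item Parallel spheres of colours $a$ and $a'$ can be replaced by one of colour $a+a'$. Reversing a sphere has the same effect as negating its colour.
\item Adding a meridian of colour $a'$ to a sphere of colour $a$ multiplies the result by $b(a,a')$.
\item $z(V)=c_q^{-1}\sum_{a}w_a$ and $c_q^2=|A|$.
\end{enumerate}
\end{prop}

\begin{proof}
\step{The basis}
For $r\in H$, let $T_r\in\End(H)$ be the insertion of $r$ along a meridian in $\Sigma\times I$. Two meridians can be made disjoint in $\Sigma$, so these operators commute in the graded sense, and Lemma \ref{lem star} applies. The meridian is the core of $V$, so $r\mapsto T_r\,z(V)$ is bijective. It follows that $H$ is even, that it is an orthogonal sum of lines on which the $T_r$ act by distinct characters, and that $z(V)$ has a nonzero component in each line. Let $A$ be the set of these lines. Choose $w_a$ in the line $a$ such that
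$$\langle z(V),w_a\rangle=c=z(S).$$
The left side is the value of $S$ with $w_a$ inserted along $U$. The cylinder on $S^{n-1}$ is obtained from two balls by a surgery of index $1$, so $z(S^{n-1})$ is spanned by the vector of a ball. Our normalization therefore says that trivial spheres can be erased.

\step{Band sums}
The complement of $U\amalg U$ in $U\natural U$ is a bordism $E\colon\Sigma\amalg\Sigma\to\Sigma\#\Sigma$ with a single $1$-handle. The composite $\ol E\circ E$ is obtained from a cylinder by a surgery of index $1$. The composite $E\circ\ol E$ is turned into a cylinder by a surgery of index $2$. Since $q\geq2$, we conclude that $z(E)$ is invertible. Insertion along the band sum therefore defines a linear map $\Delta\colon H\to H\otimes H$.

A meridian of either of the two spheres is also a meridian of their band sum. Hence $\Delta(w_a)$ lies in the tensor square of the line $a$. Embedding $U\natural U$ in $S$, where all three spheres are trivial, shows that $\Delta(w_a)=w_a\otimes w_a$. This is (2).

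\step{The group law}
Insertion along two parallel copies makes $H$ a commutative algebra with unit $z(U)$. Parallel copies of a band sum are band sums of parallel copies, and parallel copies of a trivial sphere are trivial. So $x=w_aw_{a'}$ is nonzero and satisfies $\Delta x=x\otimes x$. The only such vectors are the $w_a$. The same argument applies to $x=z(U)$. Thus $A$ is a commutative monoid with $w_aw_{a'}=w_{a+a'}$ and $w_0=z(U)$.

Consider the core of $U$ and a reversed parallel copy. They bound an annulus in $U$, and cutting the annulus along a short band gives a disc in $U$ bounded by their band sum. In $S$ this disc is isotopic, relative to its boundary, to the disc which defines the band sum. So the band sum is trivial in $U$. By (2), the vector $w_a$ is invertible, and its inverse is the reversed sphere of colour $a$. Since $A$ is finite, it is a group. This proves (1) and (3).

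\step{The pairing}
Define $b$ by $T_{w_{a'}}w_a=b(a,a')w_a$. It is multiplicative in $a'$ by (3). The number $c\,b(a,a')$ is the value of $S$ with a Hopf link of colours $a$ and $a'$. Each component of this link is a meridian of the other, up to a reversal when $q$ is even. So $b(a',a)=b(a,a')^{(-1)^{q+1}}$, and $b$ is a bilinear pairing with values in $U(1)$. It is perfect because distinct lines have distinct characters.

\step{The surgery vector}
Multiplication by $w_a$ is an insertion along $S^q\times\mathrm{pt}$ in $\Sigma\times I$. By Lemma \ref{lem star} it is a normal operator. It has finite order, so it is unitary, and $\|w_a\|=\|w_0\|$. Each of $U\times I$ and $V\times I$ consists of a $0$-handle and a $q$-handle, so $\|w_0\|^2=\|z(V)\|^2=c\,c_q$. Expanding $z(V)$ in our orthogonal basis gives $z(V)=c_q^{-1}\sum w_a$. Taking norms gives $c_q^2=|A|$.
\end{proof}

\begin{rem}\label{rem local system}
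The group $A$ is naturally a local system on $X$. Indeed, the automorphisms of the structure on $\DD$ act on $H$, and all the constructions above are equivariant. Up to homotopy these automorphisms form the fundamental group of the homotopy fibre of $X\to BSO$, which is an extension of $\pi_1X$ by the image of $\pi_1SO$. The generator of $\pi_1SO$ is realized by a full rotation of one factor of $\DD$. This rotation is an isotopy of $\Sigma$, so it acts trivially on $H$. Thus $\pi_1X$ acts on $(A,b)$.
\end{rem}

\section{The quadratic action}\label{sec Q}

\subsection{The definition on chains}

Let $W$ be an $X$-manifold of dimension $n+1$, with a handle decomposition ordered by index. Let $W_j$ be the union of the handles of index at most $j$, and let $C_*(W;A)$ be the associated chain complex with local coefficients. Identifying each $(q+1)$-handle with $\DD$ makes its attaching sphere a parametrized sphere in $\partial W_q$, and a chain $a\in C_{q+1}(W;A)$ gives a colour to each of these spheres. By Proposition \ref{prop colours}(3) and Remark \ref{rem local system}, the resulting insertion does not depend on the identifications. Since $z(\partial W_q)>0$ by Proposition \ref{prop z}, we can define
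$$Q(a)=\frac{z(\partial W_q;a)}{z(\partial W_q)}.$$
This quotient is unchanged by surgeries of index at most $q$ away from the coloured spheres.

\begin{lemma}\label{lem cycle}
If $\partial a\neq0$, then $Q(a)=0$.
\end{lemma}

\begin{proof}
Consider the belt sphere $S^{q+1}\subset\partial W_q$ of a $q$-handle, and let $d\in A$ be the coefficient of this handle in $\partial a$. The coloured spheres meet the belt sphere transversally in finitely many points. Small discs in the belt sphere around these points are bounded by meridians or reversed meridians. Give all of them the colour $a'$. By Proposition \ref{prop colours}(4) this multiplies $Q(a)$ by $b(d,a')^{\pm1}$.

On the other hand, we may replace these spheres by their band sum inside the belt sphere. It bounds two complementary discs there, and one of them misses all the coloured spheres. The two discs define the same parametrized sphere, because they are isotopic relative to their boundary in the boundary of the handle. So the band sum is trivial and can be erased. If $Q(a)\neq0$, then $b(d,a')=1$ for all $a'$, and hence $d=0$.
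\end{proof}

\subsection{Invariance}

\begin{prop}\label{prop Q}
The function $Q$ induces a function $Q_W\colon H_{q+1}(W;A)\to U(1)$ which does not depend on the handle decomposition. It is natural for $X$-embeddings $W\to W'$, and
\begin{equation}\label{eq quadratic}
Q_W(x+y)=Q_W(x)\,Q_W(y)\,b(x\cdot y),
\end{equation}
where $x\cdot y$ is the intersection product, with a sign convention which depends only on $q$.
\end{prop}

\begin{proof}
\step{Handle moves}
By Cerf's theorem \cite{Cerf}, see also \cite[Theorem 4.2.12]{GS}, two ordered handle decompositions are related by isotopies, slides between handles of equal index, and births and deaths of cancelling pairs attached inside a ball. Each move carries cycles to cycles in the same homology class, and we check that it preserves $Q$.

Isotopies, and moves which involve no $(q+1)$-handle, do not change $\partial W_q$ with its coloured spheres. A slide of a $(q+1)$-handle $h_1$ over $h_2$ replaces its attaching sphere by the band sum with a parallel copy of the attaching sphere of $h_2$. Identify the coefficient groups along the band. Then the new handle is $h_1'=h_1+h_2$, and
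$$a_1h_1'+a_2h_2=a_1h_1+(a_1+a_2)h_2.$$
The two colourings give the same insertion by Proposition \ref{prop colours}(2) and (3). In a cancelling pair of indices $(q,q+1)$, the upper handle has coefficient $0$ in every cycle, and the lower one is a surgery of index $q$ away from the other spheres. In a cancelling pair of indices $(q+1,q+2)$, the lower handle is attached along a trivial sphere, which can be erased whatever its colour.

\step{Embeddings}
If $W$ lies in the interior of $W'$, extend its handle decomposition to $W'$ and reorder the handles. The new handles of index at most $q$ are attached away from the old coloured spheres. In a cycle coming from $W$, the new $(q+1)$-handles have colour $0$. So the value of $Q$ on this cycle is unchanged.

\step{Homologous cycles}
Let $a$ be a cycle, $h$ a $(q+2)$-handle and $d\in A$. We show that $Q(a+\partial(dh))=Q(a)$. Both sides depend only on $W_{q+1}$. This manifold contains a smaller copy of itself. In the complementary collar it contains a neighbourhood $S^{q+1}\times D^{q+1}$ of the attaching sphere of $h$. As an $X$-manifold, this neighbourhood is a ball with a $(q+1)$-handle $h_0$ attached along a trivial sphere.

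By the previous step, $W_{q+1}$ has a handle decomposition in which $a+dh_0$ is a cycle with value $Q(a)$. Handle moves carry it to a cycle for the original decomposition of $W_{q+1}$, with the same value and the same homology class. That decomposition has no $(q+2)$-handles, so this cycle must be $a+\partial(dh)$. Hence $Q_W$ is well defined and natural, so far with values in $\C$.

\step{The quadratic law}
Represent $x$ and $y$ by cycles $a$ and $a'$ in two thin copies of $W_{q+1}$ in general position. Their spines meet transversally in finitely many points, all interior to $(q+1)$-cells. By naturality we may compute $Q_W(x+y)$ in the union of the two copies.

This union has the following handle decomposition. Start with the two copies of $W_q$ and one ball around each intersection point. The two cores through this point meet the boundary of the ball in a Hopf link. Join the ball to the two copies of $W_q$ by $1$-handles running along these cores. What remains of each core is a disc, and gives a $(q+1)$-handle. Its attaching sphere is the band sum of the original one with components of the Hopf links.

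Undo the band sums by Proposition \ref{prop colours}(2), and then remove the $1$-handles. We are left with $Q(a)Q(a')$, times one factor for each Hopf link. By Proposition \ref{prop colours}(4) this factor is the pairing of the two colours, raised to the sign of the intersection point. This is \eqref{eq quadratic}. Finally, $|Q_W|$ is multiplicative on a finite group and $Q_W(0)=1$, so $|Q_W|=1$.
\end{proof}

\begin{prop}\label{prop is CS}
Under Poincar\'e duality the functions $Q_W$ form a quadratic action on $X$, and $z$ is an abelian Chern--Simons invariant for it.
\end{prop}

\begin{proof}
\step{Bordism invariance}
Consider a surgery between closed manifolds $W$ and $W'$, and a class of degree $q+1$ on its trace. Let $W_0$ be the common part of $W$ and $W'$. Since the handle is contractible, the class lifts to the cohomology relative to the handle, which is $H^{q+1}(W_0,\partial W_0;A)$. Its restrictions to $W$ and $W'$ are thus extensions by zero of one class on $W_0$. By naturality, $Q_W$ and $Q_{W'}$ agree on them. Together with \eqref{eq quadratic}, this shows that $Q$ is a quadratic action, after replacing $b$ by $b^{-1}$ if the sign convention requires it. By naturality again, $Q_W$ is computed on the double when $W$ has boundary.

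\step{The value on a boundary}
Let $W$ have $h_j$ handles of index $j$, and write $C_j$ and $H_j$ for its chain and homology groups with coefficients in $A$. Set $c_{q+1}=c_q^{-1}$, so that $c_j=c^{(-1)^j}$ for all $j\leq q+1$. By Proposition \ref{prop z}(2), Proposition \ref{prop colours}(5), equation \eqref{eq high} and Lemma \ref{lem cycle},
$$z(\partial W)=\prod_jc_j^{h_j}\sum_{a\in C_{q+1}}Q(a)=\prod_jc_j^{h_j}\cdot|\partial C_{q+2}|\sum_{x\in H_{q+1}}Q_W(x).$$
We have
$$|\partial C_{q+2}|=\prod_{j\geq q+2}\big(|C_j|/|H_j|\big)^{(-1)^{j-q}}.$$
Since $c^2=|A|^{(-1)^q}$, for $j\geq q+2$ we get $c_j^{h_j}\,|C_j|^{(-1)^{j-q}}=c^{(-1)^jh_j}$. Therefore
$$z(\partial W)=c^{\chi(W)}\prod_{i\geq1}|H_{q+1+i}|^{(-1)^i}\sum_{x\in H_{q+1}}Q_W(x)=G(W).$$
The remaining conditions hold for every positive invariant.
\end{proof}

\section{The classification}\label{sec main}

\subsection{The theorem}

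\begin{thm}\label{thm main}
Let $n=2q+1\geq5$ and let $B$ be a structure. For an invariant $Z$ of closed $n$-dimensional $B$-manifolds, the following are equivalent.
\begin{enumerate}
\item It is the partition function of a unitary TFT, which is then unique up to isomorphism.
\item It is a positive invariant.
\item There are a map $X\to B$ whose homotopy fibres are $\pi$-finite $(q-1)$-types, a quadratic action $(A,b,Q)$ on $X$, and an abelian Chern--Simons invariant $z$ for this action, such that
$$Z(M)=\int_{f\in\Map_B(M,X)}z(M,f).$$
\end{enumerate}
Given $X$ and $(A,b,Q)$, an invariant $z$ exists if and only if all closed $X$-manifolds of dimension $n+1$ have Gauss sum $1$, and it is unique up to a character of $\Omega_n^X$.
\end{thm}

\begin{proof}
The equivalence of (1) and (2) is Proposition \ref{prop reconstruction}. Proposition \ref{prop CS positive} and Lemma \ref{lem gauging} show that (3) implies (2). Propositions \ref{prop X}, \ref{prop finite}, \ref{prop z} and \ref{prop is CS} show that (1) implies (3). The last sentence is Proposition \ref{prop anomaly}.
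\end{proof}

\subsection{Rigidity and mapping class groups}

We now take $B=BSO$.

\begin{cor}\label{cor countable}
In each odd dimension $n\geq5$ there are only countably many oriented unitary TFTs. The partition function of each of them takes its values in a single cyclotomic field.
\end{cor}

\begin{proof}
The space $X$ has finitely many components. Each of them has finitely generated homology groups and the rational homology of $BSO$. Since $n$ is odd, $\Omega_n^X$ is finite. The bundle with fibre $K(A,q+1)$ over $X$ has the rational homology of $X$, so $Q$, being trivial on zero classes, is a character of a finite group. There are countably many choices for $X\to BSO$ and $(A,b)$, and then finitely many for $Q$ and $z$. This proves the first statement.

Let $Q$ have order $m$. The sum of the values of $Q_W$ vanishes unless $Q_W$ is trivial on the radical of the cup pairing. In that case $Q_W$ descends to the quotient by the radical, where it is the product of a homogeneous quadratic form and a character. Completing the square and using Milgram's formula \cite[Appendix 4]{MH}, we find that $G(W)$ is a positive multiple of a root of unity of order dividing $8m$. If $N$ is the order of $\Omega_n^X$, then $z(M,f)^N$ is such a Gauss sum. So $z(M,f)$ is zero, or its phase is a root of unity of order dividing $8mN$. By \eqref{eq modulus}, its modulus is a product of half-integral powers of the finitely many primes which divide the orders of the groups $A$.
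\end{proof}

\begin{cor}\label{cor finite}
Let $Z$ be an oriented unitary TFT of odd dimension $n\geq5$. For every closed oriented $(n-1)$-manifold $Y$, the orientation preserving diffeomorphisms of $Y$ act on $Z(Y)$ through a finite group.
\end{cor}

\begin{proof}
By Remark \ref{rem even}, the trace of a diffeomorphism $\varphi$ is the value of $Z$ on its mapping torus $M_\varphi$. This manifold is homotopy equivalent to a complex with twice as many cells as $Y$. Hence the number of components of $\Map_B(M_\varphi,X)$, the orders of its homotopy groups, and the orders of the groups $H^i(M_\varphi;A)$ are bounded independently of $\varphi$. By the previous proof the phases of $z$ lie in a finite set. Theorem \ref{thm main} and \eqref{eq modulus} now show that the trace takes only finitely many values. In a group of unitary matrices with finitely many traces the identity is isolated, so the group is finite.
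\end{proof}

\begin{rem}
The data in Theorem \ref{thm main} are local, although no locality beyond Atiyah's gluing axiom was assumed. In view of \cite{FHLT}, one should expect each of these theories to extend to the $(\infty,n)$-category of bordisms of \cite{CS}. The Chern--Simons factor will require an enlarged target, as it does in dimension three \cite{FST}. We do not construct such an extension here.
\end{rem}

\end{document}
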